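\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\ri}{\mathrm i}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\bS}{\mathbf S}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Critical Window for Long Random Matrices\\ and Tensor Unfolding}
\author{Claude}
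\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rank one perturbations of $n\times m$ random matrices with i.i.d.\ entries. The signal vectors are arbitrary, and $m\ge n$ may grow at any rate. Inside the critical window of the BBP transition, we prove that the top singular values and the overlaps of the singular vectors with the signal have a universal joint limit. It is given by the eigenvalues of the stochastic Airy operator and the boundary values of its eigenfunctions. This settles a conjecture of Ben Arous, Huang and Huang. We also determine the behavior on both sides of the window, with no gap between the regimes. As an application, we obtain the limiting accuracy of tensor unfolding at its threshold.
\end{abstract}

\section{Introduction}

Data indexed by several axes are often modeled as a low rank tensor corrupted by noise. The basic example is the spiked tensor model of Montanari and Richard \cite{MR},
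\[
\mathbf X=\beta\, v_1\otimes\cdots\otimes v_k+\mathbf W\in(\R^n)^{\otimes k},
\]
where one tries to estimate the unit vectors $v_i$ from $\mathbf X$.

For $k=2$, principal component analysis undergoes the transition discovered in \cite{BBP} by Baik, Ben Arous and P\'ech\'e. It takes place in a window of signal strengths of relative width $n^{-1/3}$. Inside this window, the eigenvalues of real Gaussian spiked covariance matrices were described in \cite{BV} by Bloemendal and Vir\'ag. Gaussian signal-plus-noise matrices with comparable dimensions were treated in \cite{BGS} by Bykhovskaya, Gorin and Sodin. F\'eral and P\'ech\'e \cite{FP1,FP2} obtained universality results for critical eigenvalues by the moment method, for symmetric entry distributions and special spike directions. The critical eigenvector overlap was found in \cite{BW} by Bao and Wang for the GUE, and recently in \cite{BWZ} by Bao, Wang and Zhu for the GOE and the Gaussian $\beta$-ensembles.

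For $k\ge3$, one can unfold $\mathbf X$ into an $n^q\times n^{k-q}$ matrix and compute its top singular vector. This leads to long matrices, whose dimensions are not comparable. Their transition was located in \cite{BHH} by Ben Arous, Huang and Huang, for general noise and polynomially related dimensions. It was located independently in \cite{F} by Feldman; see also \cite{DF}. Below the threshold, and within a relative distance $n^{-1/3+c}$ above it, the main theorems of \cite{BHH} give only upper bounds. That paper ends with the conjecture that, at the threshold, $n^{1/3}$ times the squared overlap converges to a random variable of order one.

In this paper we prove the conjecture, and replace the upper bounds on the top singular value and the left overlap by exact asymptotics. We keep the noise assumption of \cite{BHH}, allow any deterministic signal vectors, and drop the polynomial relation between the dimensions. As far as we know, the critical overlap law was not previously available for non-Gaussian noise, even for square matrices.

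We start from the master equation of Benaych-Georges and Nadakuditi \cite{BGN} and the local law of \cite{BEKYY}. The main step is a coupling with Gaussian noise, under which the coefficients of the master equation agree beyond the scale of their fluctuations. It is a Green function comparison in the sense of \cite{EYY}, carried out with the cumulant expansion of \cite{LP}. As in \cite{KY}, isotropic bounds are used to sum the third order terms. The difficulty is to make all estimates uniform in the aspect ratio and in the signal vectors, which may be localized. For Gaussian noise we extract the overlaps from \cite{BV} by convexity. The related identity between an overlap and the derivative of a resolvent is the basis of \cite{BWZ}.

Section 2 contains the main results, Section 3 the application to tensors, and Section 4 the proofs.

\medskip\noindent\textbf{Notations }
Limits are taken as $n\to\infty$. We write $\Rightarrow$ for convergence in distribution, and $O_P,o_P$ for bounds in probability. An event has high probability if its complement has probability $O(n^{-C})$ for every $C$. We write $X\prec Y$ if, for every $\ep>0$, $|X|\le n^\ep Y$ with high probability. For a matrix $A$ and real vectors $a,b$ we set $A_{ab}=a^\top Ab$.

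\section{Main Results}

\begin{assumption}\label{a:Z}
$Z$ is a real $n\times m$ matrix, where $m=m(n)\ge n$. Its entries are i.i.d., with $\E Z_{jl}=0$, $\E Z_{jl}^2=1/n$, and $\E Z_{jl}^{2p}\le C_pn^{-p}$ for every $p\ge1$.
\end{assumption}

We use the parameters
\[
\phi=\sqrt{m/n},\qquad \varrho=1+\phi^{-1}\in(1,2],\qquad \gamma=\phi\varrho^2=\phi+\phi^{-1}+2,\qquad \fn=(n/\varrho^2)^{1/3}.
\]

\subsection{The Stochastic Airy Operator}

Let $\mathsf b$ be a standard Brownian motion. For $w\in(-\infty,\infty]$, consider the operator
\[
\mathcal H_w=-\partial_x^2+x+2\mathsf b'(x)\quad\text{on }L^2(\R_+),\qquad f'(0)=wf(0),
\]
where $w=\infty$ means $f(0)=0$. The following hold almost surely, by \cite[Section 2]{BV}. The spectrum is discrete and simple, $\Lambda_1(w)<\Lambda_2(w)<\cdots$. For finite $w$, the quadratic form is closed and bounded below, its domain does not depend on $w$, and it depends on $w$ only through the term $wf(0)^2$. An eigenfunction with $f(0)=f'(0)=0$ vanishes identically.

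Let $f_{i,w}$ be the normalized eigenfunctions. Since $f(0)^2\le2\|f\|\|f'\|$, analytic perturbation theory for forms \cite[VII.4]{K} shows that $\Lambda_i$ is analytic on $\R$, with
\begin{equation}\label{e:HF}
\Lambda_i'(w)=f_{i,w}(0)^2>0.
\end{equation}
The law of $-\Lambda_1(\infty)$ is the GOE Tracy--Widom distribution. In our normalization, \cite[Theorem 1.1]{BV} reads as follows.

\begin{theorem}[Bloemendal--Vir\'ag]\label{t:BV}
Let $Z$ be Gaussian. For $\theta>-\phi$, let $\Sigma_\theta=\diag(1+\theta/\phi,1,\dots,1)$, and let $\mu_1(\theta)\ge\mu_2(\theta)\ge\cdots$ be the eigenvalues of $\phi^{-1}\Sigma_\theta^{1/2}ZZ^\top\Sigma_\theta^{1/2}$. If $\fn(1-\theta_n)\to w\in(-\infty,\infty]$, then $\fn^2(\gamma-\mu_i(\theta_n))\Rightarrow\Lambda_i(w)$. This holds jointly for finitely many indices $i$ and sequences $\theta_n$, with a common $Z$ and a common $\mathsf b$.
\end{theorem}

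\subsection{Rank One Perturbations of Long Random Matrices}

Let $v\in\R^n$ and $u\in\R^m$ be deterministic unit vectors, and let $\la=\la_n\ge0$ be bounded. Write the singular value decomposition
\[
Y=\la\sqrt\phi\,vu^\top+Z=\sum_{i=1}^n\hat s_i\hat v_i\hat u_i^\top,\qquad \hat s_1\ge\dots\ge\hat s_n\ge0.
\]
The regime is determined by the limit
\begin{equation}\label{e:w}
\fn(1-\la^2)\longrightarrow w\in[-\infty,\infty].
\end{equation}
Every sequence has a subsequence along which this limit exists.

\begin{theorem}\label{t:eig}
Suppose that Assumption \ref{a:Z} and \eqref{e:w} hold, and fix $K\ge1$.

(a) If $w>-\infty$, then jointly for $i\le K$,
\begin{equation}\label{e:eig}
\frac{\fn^2}{\phi}\big(\hat s_i^2-(\phi+1)^2\big)\Rightarrow-\Lambda_i(w).
\end{equation}

(b) If $w=-\infty$, let $s_*=\sqrt{\phi^2+(\la^2+\la^{-2})\phi+1}$. Then $(\hat s_1-\phi-1)/(s_*-\phi-1)\to1$ in probability. If in addition $\la\le1+n^{-c}$ for some $c>0$, then
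\begin{equation}\label{e:clt}
\sqrt{\frac n{\la^2-1}}\,(\hat s_1-s_*)\Rightarrow\mathcal N(0,1).
\end{equation}
\end{theorem}

Thus an outlier separates from the edge exactly when $n^{1/3}(\la-1)\to\infty$. The singular vectors have three regimes.

\begin{theorem}\label{t:ev}
Suppose that Assumption \ref{a:Z} and \eqref{e:w} hold, and fix $K\ge1$.

(a) If $w\in\R$, then jointly for $i\le K$ and jointly with \eqref{e:eig},
\[
(\varrho n)^{1/3}\ip{\hat v_i,v}^2\Rightarrow f_{i,w}(0)^2.
\]
Moreover $\sqrt\phi\,\ip{\hat u_i,u}=(1+o_P(1))\ip{\hat v_i,v}$.

(b) If $w=\infty$, then jointly for $i\le K$ and jointly with \eqref{e:eig},
\[
\frac{n(1-\la^2)^2}{1+\la^2/\phi}\ip{\hat v_i,v}^2\Rightarrow g_i^2,
\]
where the $g_i$ are independent standard normal variables, independent of $\mathsf b$.

(c) If $w=-\infty$, then
\[
\ip{\hat v_1,v}^2=(1+o_P(1))\frac{\la^4-1}{\la^4+\la^2/\phi},\qquad
\ip{\hat u_1,u}^2=(1+o_P(1))\frac{\la^4-1}{\la^2(\la^2+\phi)}.
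\]
\end{theorem}

\begin{remark}
Take $\la=1$ and $\phi\to\phi_*\in[1,\infty]$. Then
\[
n^{1/3}\ip{\hat v_1,v}^2\Rightarrow(1+1/\phi_*)^{-1/3}f_{1,0}(0)^2,
\]
and the limit is almost surely positive and finite. This is the conjecture of \cite{BHH}.
\end{remark}

\begin{remark}
By \eqref{e:clt}, the outlier fluctuates on the scale $\sqrt{(\la-1)/n}$ for every $\phi$. The additional factor $1/\phi$ in the error term of Theorem 2.3 in the October 2021 preprint of \cite{BHH} should therefore be removed. We do not use that theorem.
\end{remark}

The formula for $s_*$ and those in Theorem \ref{t:ev}(c) appear in \cite{BGN,BHH}. In \cite{BHH} they require $m\le n^C$ and $\la\ge1+n^{-1/3+c}$. Feldman \cite{F} allows $m/n$ to diverge at any rate, but his results concern a fixed limiting $\la$, and require i.i.d.\ signal entries or Gaussian noise. For spiked covariance matrices, an analogue of Theorem \ref{t:ev}(b) was proved in \cite{BKYY} by Bloemendal, Knowles, Yau and Yin, for polynomially related dimensions and spikes polynomially separated from the window.

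In some respects the earlier results remain stronger. Our limits come without rates, so they do not replace the high probability bounds of \cite{BHH}. We treat rank one only, and we assume all moments where \cite{F} needs four.

\section{Tensor PCA}

Let the entries of $\mathbf W$ be i.i.d.\ and satisfy the moment conditions of Assumption \ref{a:Z}. Choose a set $\mathbb I$ of $q\le k/2$ axes, where $k$ and $q$ may depend on $n$. Let $\mathsf{Mat}_{\mathbb I}(\mathbf X)$ be the $n^q\times n^{k-q}$ unfolding whose rows are indexed by these axes. Denote its top left singular vector by $\hat v_{\mathbb I}$, and put $v_{\mathbb I}=\bigotimes_{i\in\mathbb I}v_i$. The threshold is $\beta=n^{(k-2)/4}$ for every $q$ \cite{BHH}. The behavior at the threshold does depend on $q$.

\begin{theorem}
Let $\beta=(1+an^{-q/3})\,n^{(k-2)/4}$ with $a\in\R$ fixed. Put $\varrho_*=1$ if $q<k/2$ for all $n$, and $\varrho_*=2$ if $q=k/2$ for all $n$. Then
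\[
n^{q/3}\ip{\hat v_{\mathbb I},v_{\mathbb I}}^2\Rightarrow\varrho_*^{-1/3}f_{1,w}(0)^2,\qquad w=-2a\varrho_*^{-2/3}.
\]
\end{theorem}

\begin{proof}
The matrix $n^{-(q-1)/2}\mathsf{Mat}_{\mathbb I}(\mathbf X)$ has the form $Y$, with dimensions $(n^q,n^{k-q})$, $\phi=n^{k/2-q}$ and $\la=1+an^{-q/3}$. Since $\varrho\to\varrho_*$, Theorem \ref{t:ev}(a) applies with the stated $w$.
\end{proof}

At the threshold the overlap is therefore of exact order $n^{-q/6}$. Unfolding along a single axis gives the largest overlap, while the most balanced unfolding has the sharpest transition.

\section{Rank One Perturbations of Long Random Matrices}

Sections 4.1 and 4.2 provide the resolvent estimates and the master equation. Section 4.3 treats Gaussian noise, and Section 4.4 compares general noise with Gaussian noise. The theorems are proved in Sections 4.5 and 4.6 under the assumption $m\le n^{200}$, which is in force until we remove it in Section 4.7.

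\subsection{Long Random Matrices}

Let $H=ZZ^\top/\phi$, with eigenvalues $\mu_1\ge\dots\ge\mu_n$. Put
\[
R=(z-H)^{-1},\qquad S=(z-Z^\top Z/\phi)^{-1},\qquad \fm=n^{-1}\Tr R.
\]
We work with the linearization
\begin{equation}\label{e:G}
G(z)=\begin{pmatrix}z&-Z/\phi\\-Z^\top/\phi&1/\phi\end{pmatrix}^{-1}
=\begin{pmatrix}R&RZ\\Z^\top R&\phi+Z^\top RZ\end{pmatrix},
\end{equation}
whose lower right block equals $\phi zS$. We view $\R^n$ and $\R^m$ as the summands of $\R^{n+m}$, with coordinates indexed by $j$ and $l$ respectively. From now on $a$ and $b$ denote deterministic real unit vectors, each lying in one of the summands.

Write $z=\gamma+\kappa+\ri\eta$. By \eqref{e:G}, $G_{aa}$ is a real constant plus $\int(z-x)^{-1}d\nu_a(x)$, where $\nu_a$ is a positive measure on the spectrum of $H$. By Cauchy--Schwarz,
\begin{equation}\label{e:ward}
|\partial_zG_{ab}|^2\le\int\frac{d\nu_a}{|z-x|^2}\int\frac{d\nu_b}{|z-x|^2}=\frac{|\Im G_{aa}\,\Im G_{bb}|}{\eta^2}.
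\end{equation}

Let $t=t(z)$ be the root of $t+1/t=z-\phi-\phi^{-1}$ with $|t|<1$. Define
\[
t_1=\frac t{1+t/\phi},\qquad \Pi=\diag\big(t_1I_n,(\phi+t)I_m\big),\qquad \Psi=\sqrt{\frac{|\Im t|}{n\eta}}+\frac1{n\eta}.
\]
Fix a large constant $C_0$ and let $\bS=\{-1\le\kappa\le C_0,\ n^{-3/4}\le\eta\le C_0\}$. On $\bS$ we have $|z|\asymp\phi$, $|t|\asymp1$, $\Re t>0>\Im t$, and
\begin{equation}\label{e:t}
t=1-\sqrt{z-\gamma}+O(|z-\gamma|),\qquad
|\Im t|\asymp\begin{cases}\eta/\sqrt{\kappa+\eta},&\kappa\ge0,\\ \sqrt{|\kappa|+\eta},&\kappa\le0.\end{cases}
\end{equation}
For every $Z$, the matrices $G$ and $\partial_zG$ are bounded by $n^C$ on $\bS$. By a net argument, each bound below therefore holds simultaneously for all $z\in\bS$.

The next result is \cite[Theorems 2.4 and 2.10]{BEKYY}, applied to $ZZ^\top/\phi$ and to $Z^\top Z/\phi$.

\begin{theorem}[Rigidity and Isotropic Local Law]\label{t:law}
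We have $|\mu_1-\gamma|\prec n^{-2/3}$. Uniformly for $z\in\bS$,
\begin{align*}
|R_{ab}-t_1\ip{a,b}|&\prec\Psi&&(a,b\in\R^n),\\
|S_{ab}-z^{-1}(1+t/\phi)\ip{a,b}|&\prec\phi^{-2}\Psi&&(a,b\in\R^m).
\end{align*}
\end{theorem}

We also need bounds on the off-diagonal block.

\begin{lemma}\label{l:law}
Uniformly for $z\in\bS$, we have $|(G-\Pi)_{ab}|\prec1$. The stronger bound $|(G-\Pi)_{ab}|\prec\Psi$ holds if $a$ and $b$ lie in the same summand, or if one of them is a coordinate vector, or if $Z$ is Gaussian.
\end{lemma}

\begin{proof}
If $a$ and $b$ lie in the same summand, this is Theorem \ref{t:law}. So let $a\in\R^n$ and $b\in\R^m$.

Let $y$ be the $l$-th column of $Z$, and let $R'$ be $R$ with this column removed. The Sherman--Morrison formula gives
\[
G_{al}=\phi^{-1}G_{ll}\,a^\top R'y,\qquad R'_{aa}=G_{aa}-G_{al}^2/G_{ll}.
\]
With high probability $|G_{ll}|\asymp\phi$. By independence, $|a^\top R'y|^2\prec\|R'a\|^2/n=|\Im R'_{aa}|/(n\eta)$. Hence
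\[
|G_{al}|^2\prec\frac{|\Im t|+\Psi+|G_{al}|^2}{n\eta}.
\]
As $n\eta\ge n^{1/4}$, this gives $|G_{al}|\prec\Psi$.

Next let $y$ be the $j$-th row of $Z$, and let $S'$ be $S$ with this row removed. Then
\[
G_{jb}=zG_{jj}\,y^\top S'b,\qquad S'_{bb}=S_{bb}-G_{jb}^2/(\phi zG_{jj}).
\]
With high probability $|zG_{jj}|\asymp\phi$, and $|\Im S_{bb}|\prec\phi^{-2}(|\Im t|+\Psi)$. The same argument gives $|G_{jb}|\prec\Psi$. For Gaussian $Z$, rotation invariance reduces general $a,b$ to coordinate vectors.

Finally, for $\eta\ge1$ we have $|G_{ab}|\le\|Zb\|\prec1$. By \eqref{e:ward}, $|\partial_\eta G_{ab}|\prec1/\eta$. Integrating in $\eta$ gives $|G_{ab}|\prec1$ on $\bS$.
\end{proof}

\subsection{Master Equation}

Let $U=(v,u/\sqrt\phi)$, an $(n+m)\times2$ matrix, and let $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Define
\[
M=U^\top GU=\begin{pmatrix}\cA&\cB\\\cB&\cC\end{pmatrix},\qquad M_0=U^\top\Pi U=\diag(t_1,1+t/\phi),
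\]
\[
D=\det(I-\la M\sigma)=(1-\la\cB)^2-\la^2\cA\cC.
\]
Note that $\det M_0=t$. Put $\hat\mu_i=\hat s_i^2/\phi$ and $\pi_i=(\ip{\hat v_i,v},\sqrt{\hat\mu_i}\,\ip{\hat u_i,u})^\top$. Weyl's inequalities give $\mu_{i+1}\le\hat\mu_i\le\mu_{i-1}$.

\begin{lemma}\label{l:master}
Let $\hat M$ be $M$ with $Z$ replaced by $Y$. Then
\begin{gather}
\hat M=\frac1D\begin{pmatrix}\cA&\cB+\la\det M\\\cB+\la\det M&\cC\end{pmatrix}
=\begin{pmatrix}0&0\\0&1\end{pmatrix}+\sum_i\frac{\pi_i\pi_i^\top}{z-\hat\mu_i},\label{e:Mhat}\\
\sum_i\frac1{z-\hat\mu_i}=n\fm+\frac{D'}D.\label{e:trace}
\end{gather}
For real $E>\mu_1$, we have $\hat\mu_1<E$ if and only if $\la h(E)<1$, where $h=\cB+\sqrt{\cA\cC}$.
\end{lemma}

\begin{proof}
Replacing $Z$ by $Y$ changes $G^{-1}$ into $G^{-1}-\la U\sigma U^\top$. Hence $\hat M=(I-\la M\sigma)^{-1}M$, which is the first formula in \eqref{e:Mhat}. The second is \eqref{e:G} for $Y$. Taking determinants gives $\prod_i(z-\hat\mu_i)=D\prod_i(z-\mu_i)$, and \eqref{e:trace} follows.

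By Schur complements, $G(E)$ is positive definite, and $\hat\mu_1<E$ exactly when $G(E)^{-1}-\la U\sigma U^\top$ is positive definite. This happens exactly when both eigenvalues $\la(\cB\pm\sqrt{\cA\cC})$ of $\la M\sigma$ are less than $1$.
\end{proof}

\subsection{Gaussian Noise}

\begin{proposition}\label{p:gauss}
For Gaussian $Z$, Theorem \ref{t:eig} holds, and so do the statements about $\hat v_i$ in Theorem \ref{t:ev}(a),(b). For \eqref{e:clt} it is enough that $w=-\infty$ and $\la\to1$.
\end{proposition}

We first reduce to the model of Theorem \ref{t:BV}. By rotation invariance we may take $v=e_1$, and the law of $YY^\top$ depends on the first row of $Y$ only through its norm. Let $y$ be an independent copy of that row, let $z_1$ be the first row of $Z$, and define $\theta_*$ by $1+\theta_*/\phi=\|y\|^2/\|z_1\|^2$. Then $YY^\top$ has the law of $\Sigma_{\theta_*}^{1/2}ZZ^\top\Sigma_{\theta_*}^{1/2}$, and we identify the two matrices in this section. We have
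\[
\|z_1\|^2=\phi^2+O_P(\phi n^{-1/2}),\qquad \|y\|^2=\phi^2+\la^2\phi+O_P(\phi n^{-1/2}),
\]
so $\theta_*=\la^2+O_P(n^{-1/2})$.

The $\mu_i(\theta)$ are the top $n$ eigenvalues of $Z^\top Z/\phi+\theta z_1z_1^\top/\phi^2$. They therefore increase with $\theta$, and $\mu_1(\theta)+\dots+\mu_i(\theta)$ is convex. First order perturbation theory gives
\begin{equation}\label{e:overlap}
\hat\mu_i=\mu_i(\theta_*),\qquad \ip{\hat v_i,v}^2=\frac{\phi+\theta_*}{\mu_i(\theta_*)}\,\mu_i'(\theta_*).
\end{equation}

Let $d_i$ be the squared first coordinate of the $i$-th unit eigenvector of $H$. We may write $d_i=g_i^2/\sum_{j\le n}g_j^2$, with $g$ a standard Gaussian vector independent of the $\mu_j$. Almost surely, for $\theta\ne0$ the $\mu_i(\theta)$ are the roots of
\begin{equation}\label{e:secular}
\theta\,T_v(z)=1,\qquad T_v(z)=\sum_j\frac{r_j}{z-\mu_j},\qquad r_j=\frac{\mu_jd_j}\phi.
\end{equation}

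\begin{proof}[Proof of Proposition \ref{p:gauss} for $w>-\infty$]
With probability tending to one, $\theta_*$ lies between $\la^2-n^{-2/5}$ and $\la^2+n^{-2/5}$. Monotonicity and Theorem \ref{t:BV} give \eqref{e:eig}.

Let $w$ be finite, and set $y_i(x)=\fn^2(\gamma-\mu_i(1-x/\fn))$. The functions $y_1+\dots+y_i$ are concave, and their finite dimensional distributions converge to those of $\Lambda_1+\dots+\Lambda_i$. By Skorokhod's representation we may assume that, almost surely, they converge at all rational $x$ and $\fn(1-\theta_*)\to w$. Concave functions which converge on a dense set to a differentiable limit converge locally uniformly, together with their derivatives. By \eqref{e:HF},
\[
\fn\mu_i'(\theta_*)=y_i'\big(\fn(1-\theta_*)\big)\Rightarrow f_{i,w}(0)^2,
\]
jointly with \eqref{e:eig}. The prefactor in \eqref{e:overlap} is $\varrho^{-1}+o_P(1)$, and $\varrho\fn=(\varrho n)^{1/3}$. This proves the claim.

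Let $w=\infty$. Put $x=\mu_i(\theta_*)$, $x_0=\mu_1(1)$ and $F(z)=T_v(z)-r_i/(z-\mu_i)$. Differentiating \eqref{e:secular} in $\theta$ gives
\begin{equation}\label{e:sub}
\mu_i'(\theta_*)=\frac{-1}{\theta_*^2T_v'(x)}=\frac{r_i}{(1-\theta_*F(x))^2-\theta_*^2r_iF'(x)}.
\end{equation}
The preceding paragraph, applied at $\theta=1$, shows that
\[
\sum_j\frac{r_j}{(x_0-\mu_j)^2}=\frac1{\mu_1'(1)}=O_P(n^{1/3}).
\]
By Theorem \ref{t:BV}, $x-\mu_i=o_P(n^{-2/3})$ and $x_0-x=O_P(n^{-2/3})$, and the gaps next to $\mu_i$ have exact order $n^{-2/3}$. Hence $|x_0-\mu_j|\le O_P(1)|x-\mu_j|$ uniformly in $j\neq i$. It follows that $F'(x)=O_P(n^{1/3})$. Since $T_v(x_0)=1$, it also follows that
\[
F(x)-1=(x_0-x)\sum_{j\ne i}\frac{r_j}{(x-\mu_j)(x_0-\mu_j)}-\frac{r_i}{x_0-\mu_i}=O_P(n^{-1/3}).
\]
Now $r_i=(1+o_P(1))\varrho^2g_i^2/n$ and $1-\la^2\gg n^{-1/3}$. So the denominator in \eqref{e:sub} is $(1+o_P(1))(1-\la^2)^2$. Inserting this in \eqref{e:overlap} gives Theorem \ref{t:ev}(b).
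\end{proof}

Just above the window we cannot afford the factor $n^\ep$ hidden in $\prec$. The next lemma avoids it. Its first step adapts the loop equation argument of Bourgade, Mody and Pain \cite{BMP}.

\begin{lemma}\label{l:out}
Let $Z$ be Gaussian and $E=\gamma+\kappa$, with $\kappa=O(1)$ and $n^{2/3}\kappa\to\infty$. Put $\psi_0=n^{-1/2}\kappa^{-1/4}$. Then $T_v(E)-t(E)=O_P(\psi_0)$. If $\kappa\to0$, then $(T_v(E)-t(E))/(\varrho\psi_0)\Rightarrow\mathcal N(0,1)$.
\end{lemma}

\begin{proof}
\emph{Step 1: off the real axis.} Let
\[
T(z)=\frac1{n\phi}\sum_i\frac{\mu_i}{z-\mu_i}=\frac1m\sum_{j,l}Z_{jl}G_{jl},\qquad Q=(T-t)(T-1/t),\qquad Q_1=2T-t-1/t.
\]
We have $\fm=(1+\phi T)/z$ and $m^{-1}\sum_lG_{ll}=\phi+T$, and therefore $T-\fm(1+T/\phi)=-Q/z$. The derivatives with respect to $Z_{jl}$ are
\[
\partial G_{jl}=\phi^{-1}(G_{jj}G_{ll}+G_{jl}^2),\qquad \partial T=\frac{2z}m(R^2Z)_{jl}.
\]
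Gaussian integration by parts in $\E[T\bar Q]$ then yields
\[
\E|Q|^2=-\frac z{mn}\E\big[\bar Q\Tr R^2H\big]-\frac{2|z|^2\phi}{m^2n}\E\big[\bar Q_1\Tr R\bar R^2H\big].
\]
Since $\sum_i\mu_i|z-\mu_i|^{-2}=n\phi|\Im T|/\eta$, we obtain
\[
\E|Q|^2\le C\,\E\Big[\frac{|Q||\Im T|}{n\eta}+\frac{|Q_1||\Im T|}{(n\eta)^2}\Big].
\]

Take $|z-E|=\kappa/2$ and $\eta\ge\kappa/4$. Then $\Im(1/t)\asymp|t-1/t|\asymp\sqrt\kappa$, while $\Im T<0$. Put $X=|T-t|$ and $\Delta=|T-1/t|$. It follows that
\[
|\Im T|+|Q_1|+\sqrt\kappa\le C\Delta,\qquad \Delta\le X+C\sqrt\kappa.
\]
Since $|Q|=X\Delta$, Young's inequality gives
\[
c\kappa\,\E X^2\le\E X^2\Delta^2\le\frac{C\,\E\Delta^2}{(n\kappa)^2}\le\frac{C(\E X^2+\kappa)}{(n\kappa)^2}.
\]
As $\mathcal K:=n\kappa^{3/2}\to\infty$, we conclude that $\E X^2\le C\kappa/\mathcal K^2$. By conjugation this also holds for $\eta\le-\kappa/4$, so it holds on two thirds of the circle.

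\emph{Step 2: the real axis.} By Theorem \ref{t:BV}, $\mu_1\le\gamma+\kappa/4$ with probability tending to one. On this event $T-t$ is analytic in the disc $|z-E|\le\kappa/2$. In this disc,
\[
|T'(z)|\le C|\Im T(E+\ri\kappa/2)|/\kappa=O_P(\kappa^{-1/2}),
\]
so $\sup|T-t|=O_P(\sqrt\kappa)$ there. Subharmonicity of $\log|T-t|$ and Jensen's inequality give
\[
T(E)-t(E)=O_P(\sqrt\kappa\,\mathcal K^{-2/3})=o_P(\psi_0).
\]
The function $T$ is convex on $(\mu_1,\infty)$. Using the last estimate also at $E\pm\delta\kappa$, and letting $\delta\downarrow0$, we get $T'(E)=(1+o_P(1))t'(E)$.

\emph{Step 3: the weights.} With $c_i=\mu_i/(\phi(E-\mu_i))$,
\[
T_v(E)=(1+O_P(n^{-1/2}))\Big(T(E)+\frac1n\sum_ic_i(g_i^2-1)\Big).
\]
Given the $\mu_i$, the normalized sum has variance $2n^{-2}\sum c_i^2\le2\mu_1|T'(E)|/(n\phi)=O_P(\psi_0^2)$. This proves the first claim.

Suppose that $\kappa\to0$, so that $|T'(E)|=(1+o_P(1))/(2\sqrt\kappa)$. The eigenvalues below $\gamma-\kappa^{1/4}$ contribute at most $\kappa^{-1/4}T(E)$ to $|T'(E)|$. The others satisfy $\mu_i/\phi=\varrho^2+o(1)$. The conditional variance is therefore $(1+o_P(1))\varrho^2\psi_0^2$. Also $\max c_i^2/\sum c_i^2=O_P(1/\mathcal K)$, so Lyapunov's theorem applies. Finally, $n^{-1/2}=o(\psi_0)$.
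\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gauss} for $w=-\infty$]
Let $\kappa_*=(\la-1/\la)^2$ and $E_*=\gamma+\kappa_*=s_*^2/\phi$. Then $t(E_*)=\la^{-2}$. For $E>\mu_1$, we have $\hat\mu_1<E$ if and only if $\theta_*T_v(E)<1$.

At $E=E_*\pm\delta\kappa_*$ we have $\mp(t(E)-\la^{-2})\ge c\delta\sqrt{\kappa_*}\gg\psi_0$. So Lemma \ref{l:out} gives
\begin{equation}\label{e:lln}
\hat\mu_1=E_*+o_P(\kappa_*).
\end{equation}
Suppose that $\la\to1$, and take $E=E_*+2x\varrho\kappa_*^{1/4}n^{-1/2}$. Then $t(E)=\la^{-2}-(x+o(1))\varrho\psi_0$, so
\begin{equation}\label{e:clt2}
\frac{\sqrt n\,(\hat\mu_1-E_*)}{2\varrho\kappa_*^{1/4}}\Rightarrow\mathcal N(0,1).
\end{equation}
Since $\hat s_1-s_*=\phi(\hat\mu_1-E_*)/(\hat s_1+s_*)$, the statements \eqref{e:lln} and \eqref{e:clt2} are equivalent to the two claims of Theorem \ref{t:eig}(b).
\end{proof}

\subsection{Comparison with Gaussian Noise}

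A superscript $\mathsf G$ marks quantities built from a Gaussian matrix $Z^{\mathsf G}$, with the same $n,m,u,v$. For a bounded smooth function $F$ on $\R^d$, let $\|F\|$ be the sum of the sup norms of all its partial derivatives of orders $1$ to $4$.

\begin{proposition}\label{p:comp}
There is an absolute constant $C_1$ such that the following holds for all small $\ep>0$. Let $n^{-1/2}\le\psi\le n^{-1/3}$. Take at most $n^2$ triples $(z,a,b)$ with $z\in\bS$ and $\Psi(z)=O(n^\ep\psi)$. Let $\xi$ be the vector of real and imaginary parts of the numbers $\psi^{-1}(G-\Pi)_{ab}(z)$. Then, for large $n$ and every $F$,
\[
|\E F(\xi)-\E F(\xi^{\mathsf G})|\le n^{C_1\ep}\,\omega\,\|F\|,\qquad \omega:=\frac1{\sqrt n\,\psi}.
\]
\end{proposition}

\begin{proof}
In this proof, $\lesssim$ denotes a bound which holds with high probability up to a factor $n^{C\ep}$, with $C$ absolute. All resolvent entries are deterministically bounded by a power of $n$, so these bounds pass to first and second moments.

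\emph{Step 1: interpolation.} Take $Z$ and $Z^{\mathsf G}$ independent, and let $Z_\vartheta=\sqrt\vartheta Z+\sqrt{1-\vartheta}Z^{\mathsf G}$. This matrix satisfies Assumption \ref{a:Z} uniformly in $\vartheta\in[0,1]$. For a centered random variable $x$, Taylor expansion at $0$ gives
\[
\E xf(x)=\E x^2\,\E f'(x)+\tfrac12\E x^3\,\E f''(x)+O\Big((\E x^8)^{1/2}\big(\E\sup_{|y|\le|x|}|f'''(y)|^2\big)^{1/2}\Big).
\]
Apply this to each $Z_{jl}$, and apply Gaussian integration by parts to each $Z^{\mathsf G}_{jl}$. The second order terms cancel. Write $\partial$ for the derivative in the $(j,l)$ entry, and $F$ for $F(\xi(Z_\vartheta))$. We get
\begin{equation}\label{e:flow}
\Big|\frac d{d\vartheta}\E F\Big|\le Cn^{-3/2}\Big|\E\sum_{j,l}\partial^3F\Big|+Cn^{-2}\sum_{j,l}\big(\E\sup|\partial^4F|^2\big)^{1/2}.
\end{equation}
The supremum is over changes of the $(j,l)$ entry of $Z_\vartheta$ by at most $2|Z_{jl}|$.

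By the chain rule, $\partial^kF$ is a sum of partial derivatives of $F$ multiplied by products $\partial^{k_1}\xi_{\iota_1}\cdots\partial^{k_d}\xi_{\iota_d}$, where $k_1+\dots+k_d=k$. We call $(k_1,\dots,k_d)$ the type of the term. By the definition of $\|F\|$, it is enough to fix $\iota_1,\dots,\iota_d$ and to show that the product contributes $\lesssim\omega$ to \eqref{e:flow}.

\emph{Step 2: bounds on derivatives.} Let $V=(e_j,e_l/\phi)$, and write
\[
V^\top GV=N=\begin{pmatrix}N_1&N_0\\N_0&N_2\end{pmatrix},\qquad a^\top GV=(P_a,Q_a).
\]
Since $\partial G=GV\sigma V^\top G$,
\begin{equation}\label{e:der}
\partial^kG_{ab}=k!\,(P_a,Q_a)\,\sigma(N\sigma)^{k-1}(P_b,Q_b)^\top.
\end{equation}
Put $p_j=\psi+\sum_a|a_j|$ and $q_l=\psi/\phi+\sum_a|a_l|$. The sums run over the at most eight vectors which occur in $\xi_{\iota_1},\dots,\xi_{\iota_d}$. By Lemma \ref{l:law},
\begin{equation}\label{e:five}
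|P_a|\lesssim p_j,\quad|Q_a|\lesssim q_l,\quad|N_1|\lesssim1,\quad|N_2|\lesssim\phi^{-1},\quad|N_0|\lesssim\psi/\phi.
\end{equation}
Changing the $(j,l)$ entry by $x$ multiplies $GV$ on the right by
\[
(I-x\sigma N)^{-1}=\frac1{(1-xN_0)^2-x^2N_1N_2}\begin{pmatrix}1-xN_0&xN_2\\xN_1&1-xN_0\end{pmatrix}.
\]
For $|x|\lesssim n^{-1/2}\le\psi$ this preserves all five bounds in \eqref{e:five}. They therefore hold under the supremum in \eqref{e:flow}.

Let $r^2=p_j^2/\phi+q_l^2$, and let $J=\diag(1,\sqrt\phi)$. Then $\|JNJ\|\lesssim1$, $\|(P_a,Q_a)J\|^2\lesssim\phi r^2$ and $J^{-1}\sigma J^{-1}=\phi^{-1/2}\sigma$. So \eqref{e:der} gives
\[
|\partial G_{ab}|\lesssim p_jq_l,\qquad |\partial^kG_{ab}|\lesssim\phi^{1-k/2}r^2\quad(k=2,3,4).
\]

\emph{Step 3: summation.} Since $m=n\phi^2$ and $n^{-1/2}\le\psi\le n^{-1/3}$,
\[
\sum_jp_j+\phi^{-1}\sum_lq_l\lesssim n\psi,\qquad\sum_jp_j^2+\sum_lq_l^2\lesssim n\psi^2,\qquad\sum_jp_j^3+\sum_lq_l^3\lesssim1.
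\]
In particular $p_j,q_l\lesssim1$, and
\[
\sum_{j,l}(p_jq_l)^3\lesssim1,\qquad\sum_{j,l}p_jq_lr^2\lesssim n\psi,\qquad\sum_{j,l}r^4\lesssim n,\qquad\phi^{-1}\sum_{j,l}r^2\lesssim n^2\psi^2.
\]
These estimates are uniform in $\phi$. Including the prefactor $n^{-k/2}\psi^{-d}$, they give the following bounds, each of which is at most $\omega$:
\[
\begin{array}{c|ccccccc}
\text{type}&(1,1,1)&(1,2)&(1,1,1,1)&(1,1,2)&(1,3)&(2,2)&(4)\\\hline
\text{bound}&\omega^3&\omega&\omega^4&\omega^2&\omega n^{-1/2}&\omega^2&\psi
\end{array}
\]

\emph{Step 4: type $(3)$.} By \eqref{e:der},
\[
\tfrac16\partial^3G_{ab}=(N_1N_2+N_0^2)(P_aQ_b+Q_aP_b)+2N_0(N_1Q_aQ_b+N_2P_aP_b).
\]
The terms containing $N_0$ are $\lesssim\psi r^2/\phi$. They contribute $\lesssim\sqrt n\,\psi^2\le\omega$.

For the other terms we use cancellation. The derivative of $F$ which multiplies them does not depend on $(j,l)$, so the sum over $(j,l)$ factorizes. Let $\mathbf 1_n$ and $\mathbf 1_m$ be the constant unit vectors in the two summands. By Lemma \ref{l:law},
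\begin{align*}
\Big|\sum_jN_1P_a\Big|&\lesssim\sqrt n\,|G_{a\mathbf 1_n}|+\psi\sum_jp_j\lesssim\sqrt n,\\
\Big|\sum_lN_2Q_b\Big|&\lesssim\phi^{-2}\sqrt m\,|G_{b\mathbf 1_m}|+\psi\phi^{-2}\sum_lq_l\lesssim\sqrt n.
\end{align*}
The same holds with $a$ and $b$ exchanged. These terms thus contribute $\lesssim n^{-3/2}\psi^{-1}n=\omega$. Integrating \eqref{e:flow} over $\vartheta$ completes the proof.
\end{proof}

A standard smoothing argument turns this comparison into a coupling.

\begin{lemma}\label{l:couple}
Let $X,X'$ be random vectors in $\R^d$ with $|\E F(X)-\E F(X')|\le\Delta\|F\|$ for all $F$. For $0<r\le1$ they can be coupled so that $\bP(\|X-X'\|_\infty>r)\le C\Delta(d/r)^4$.
\end{lemma}

\begin{proof}
For a closed set $\Gamma$, let $\Gamma^r$ be its closed $r$-neighborhood in the sup norm. Let $F$ be the indicator of $\Gamma^{r/2}$, convolved in each coordinate with a rescaled smooth density supported in $[-r/2,r/2]$. Then $1_\Gamma\le F\le1_{\Gamma^r}$ and $\|F\|\le C(d/r)^4$. Hence $\bP(X\in\Gamma)\le\bP(X'\in\Gamma^r)+C\Delta(d/r)^4$, and Strassen's theorem \cite{S} gives the coupling.
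\end{proof}

When $X$ and $X'$ are functions of $Z$ and $Z^{\mathsf G}$, conditional distributions extend this to a coupling of the matrices. The entries of $\psi^{-1}(M-M_0)$, and $\psi^{-1}(\fm-t_1)$, are combinations of the observables in Proposition \ref{p:comp} whose coefficients have absolute sum at most one. Such a substitution does not increase $\|F\|$, so the proposition applies to these quantities.

We use the coupling twice. The first use is near the edge, on the domain
\[
\bS_\ep=\{\gamma+n^{-2/3}\zeta:\ |\Re\zeta|\le n^\ep,\ n^{-\ep}\le\Im\zeta\le n^\ep\}.
\]

\begin{lemma}\label{l:window}
Let $\delta_0=1/200$ and let $\ep$ be small. There is a coupling under which, with probability tending to one,
\[
\sup_{z\in\bS_\ep}\big(\|M-M^{\mathsf G}\|+|\fm-\fm^{\mathsf G}|\big)\le Cn^{-1/3-\delta_0}.
\]
\end{lemma}

\begin{proof}
On $\bS_\ep$ we have $\Psi+|\Im t|=O(n^{\ep-1/3})$, so we take $\psi=n^{-1/3}$. Choose a net of mesh $n^{-2\delta_0}$ in $\zeta$, with $O(n^{4\delta_0+2\ep})$ points. Apply Proposition \ref{p:comp} and Lemma \ref{l:couple} on this net, with $r=n^{-\delta_0}$. The failure probability is $O(n^{-1/6+20\delta_0+(C_1+8)\ep})=o(1)$. By \eqref{e:ward}, the derivatives of $n^{1/3}M$ and $n^{1/3}\fm$ in $\zeta$ are $\prec n^{2\ep}$. This extends the bound from the net to $\bS_\ep$.
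\end{proof}

The second use is at a real point outside the spectrum. We now display the dependence of $\hat\mu_1$ on $\la$.

\begin{lemma}\label{l:point}
Let $E=\gamma+\kappa$ with $n^{-2/3}\le\kappa\le C_0$. Assume that $\bP(\mu_1>\gamma+\kappa/2)\to0$ for both $Z$ and $Z^{\mathsf G}$. Let $\max\{n^{-1/2}\kappa^{-1/4},n^{-1/2+c}\}\le\psi\le n^{-1/3}$ for some $c>0$. Then $M(E)=M_0(E)+o_P(1)$. Moreover there is a deterministic $\varepsilon_n=o(\psi)$ such that, with $\la_\pm=\la(1\pm\varepsilon_n)$,
\[
\bP(\hat\mu_1^{\mathsf G}(\la_+)<E)-o(1)\le\bP(\hat\mu_1(\la)<E)\le\bP(\hat\mu_1^{\mathsf G}(\la_-)<E)+o(1).
\]
\end{lemma}

\begin{proof}
Take $\ep$ small compared with $c$, and let $\eta=n^{-\ep}\psi\sqrt\kappa$. Then $E+\ri\eta\in\bS$, and $\Psi(E+\ri\eta)=O(n^\ep\psi)$ by \eqref{e:t}. Proposition \ref{p:comp} and Lemma \ref{l:couple}, with $r=n^{-\ep}$, give a coupling under which $M-M^{\mathsf G}=o_P(\psi)$ at $E+\ri\eta$.

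On the event $\mu_1\le\gamma+\kappa/2$, every $z$ with $\Re z=E$ satisfies
\[
\int\frac{d\nu_a}{|z-x|^2}\le\frac C\kappa|\Im G_{aa}(E+\ri\kappa)|\prec\kappa^{-1/2}.
\]
By \eqref{e:ward}, $\|M(E)-M(E+\ri\eta)\|\prec n^{-\ep}\psi$ on this event. The same holds for $M^{\mathsf G}$. Thus $M(E)-M^{\mathsf G}(E)=o_P(\psi)$. Lemma \ref{l:law}, applied to $Z^{\mathsf G}$ at $E+\ri\eta$, shows that both matrices equal $M_0(E)+o_P(1)$.

Consequently $h(E)/h^{\mathsf G}(E)=1+o_P(\psi)$. Choose $\varepsilon_n=o(\psi)$ such that this ratio lies in $[1-\varepsilon_n,1+\varepsilon_n]$ with probability tending to one. The criterion in Lemma \ref{l:master} gives the two inequalities.
\end{proof}

\subsection{Proof of Theorems \ref{t:eig} and \ref{t:ev} for $w>-\infty$}

Here $\la^2\le1+O(n^{-1/3})$. Fix a small $\ep$, and put $L=n^{\ep/10}$ and $\tau=|1-\la^2|+n^{-1/3}$. Let $x_i=n^{2/3}(\hat\mu_i-\gamma)$, and define the measures
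\[
\nu=\sum_i\delta_{x_i},\qquad \tilde\nu=n\tau^2\sum_i\ip{\hat v_i,v}^2\delta_{x_i}.
\]
In the variable $\zeta=n^{2/3}(z-\gamma)$, Lemma \ref{l:master} expresses their Stieltjes transforms as
\[
s_\nu=n^{1/3}\fm+\partial_\zeta\log D,\qquad s_{\tilde\nu}=n^{1/3}\tau^2\hat\cA,\qquad \hat\cA:=\cA/D.
\]
We work on the event of Lemma \ref{l:window}, intersected with the event that $\|M^{\mathsf G}-M_0\|+|\fm^{\mathsf G}-t_1|\le n^{\ep/100}\Psi$ on $\bS_\ep$. By Lemma \ref{l:law}, its probability tends to one.

\medskip\noindent\emph{Step 1: a lower bound on $D$.} The estimates in this step hold for both matrices. Suppose first that $z\in\bS_\ep$ and $\Im\zeta\ge\max\{L,|\Re\zeta|\}$. There $\Psi=O(n^{-1/3}L^{-1/4})$, so $M-M_0$ and $\fm-t_1$ are $O(n^{-1/3})$. Hence $D=1-\la^2t+O(n^{-1/3})$. By \eqref{e:t}, $\Re t\le1-cn^{-1/3}\sqrt L$. It follows that $|D|\ge c\tau$, and so $|\hat\cA|\le C/\tau$.

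Since $\hat\cA$ is the Stieltjes transform of a positive measure, $|\partial_\eta\hat\cA|\le|\hat\cA|/\eta$. Thus $\eta|\hat\cA|$ is nondecreasing in $\eta$. Starting from the line $\Im\zeta=n^\ep$, we get $|\hat\cA|\le Cn^{2\ep}/\tau$ on all of $\bS_\ep$. As $|\cA|\asymp1$,
\begin{equation}\label{e:D}
|D|\ge cn^{-2\ep}\tau\quad\text{on }\bS_\ep.
\end{equation}
At $\zeta=\ri L$, the imaginary parts of $\cA$, $D$ and $\fm$ are $O(n^{-1/3}\sqrt L)$, and $|D|\ge c\tau$. Using interlacing to pass from the $\mu_i$ to the $\hat\mu_i$, we obtain
\begin{equation}\label{e:mass}
|\Im s_\nu(\ri L)|+|\Im s_{\tilde\nu}(\ri L)|\le C\sqrt L.
\end{equation}

\noindent\emph{Step 2: comparison of the measures.} On $\bS_\ep$ we have $|D-D^{\mathsf G}|\le Cn^{-1/3-\delta_0}$. By \eqref{e:D},
\[
|\hat\cA-\hat\cA^{\mathsf G}|\le Cn^{4\ep-1/3-\delta_0}\tau^{-2},\qquad |D/D^{\mathsf G}-1|\le Cn^{2\ep-\delta_0}.
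\]
Apply Cauchy's estimate to $\log(D/D^{\mathsf G})$ on discs of radius $n^{-\ep}$ in $\zeta$. For $|\Re\zeta|\le L$ and $\Im\zeta=y:=2n^{-\ep}$, we get
\begin{equation}\label{e:close}
|s_\nu-s_{\nu^{\mathsf G}}|+|s_{\tilde\nu}-s_{\tilde\nu^{\mathsf G}}|\le Cn^{4\ep-\delta_0}.
\end{equation}

Let $f$ be $1$-Lipschitz, bounded by $1$ and supported in $[-L,L]$. Let $\mathsf P_y$ be the Poisson kernel. Then $|f-f*\mathsf P_y|\le C\sqrt y$ everywhere, and $|f*\mathsf P_y(x)|\le CLy/x^2$ for $|x|\ge2L$. So
\[
|f-f*\mathsf P_y|(x)\le\frac{C\sqrt y\,L^2}{x^2+L^2}.
\]
Also $\int f*\mathsf P_y\,d\nu=-\pi^{-1}\int f(x)\Im s_\nu(x+\ri y)\,dx$, and similarly for the other three measures. Thus \eqref{e:mass} and \eqref{e:close} give, uniformly in $f$,
\begin{equation}\label{e:test}
\Big|\int f\,d(\nu-\nu^{\mathsf G})\Big|+\Big|\int f\,d(\tilde\nu-\tilde\nu^{\mathsf G})\Big|\le CLn^{4\ep-\delta_0}+C\sqrt y\,L^{3/2}=o(1).
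\end{equation}

\noindent\emph{Step 3: individual singular values and vectors.} Apply Lemma \ref{l:point} with $\kappa=Ln^{-2/3}/2$ and $\psi=n^{-1/3}$. Its hypothesis holds by Theorem \ref{t:law}. Since $\la_+$ satisfies \eqref{e:w} with the same $w$, Proposition \ref{p:gauss} shows that $\bP(x_1<L/2)\to1$.

By Proposition \ref{p:gauss} again, $x_1^{\mathsf G},\dots,x_{K+1}^{\mathsf G}$ are tight, and so are the reciprocals of their gaps. Fix a small $\delta>0$, and suppose that these points lie in $[-1/\delta,1/\delta]$ and have gaps larger than $4\delta$. The probability of this tends to one as $n\to\infty$ and then $\delta\downarrow0$.

We test \eqref{e:test} against piecewise linear functions with slopes $O(1/\delta)$. Since $\nu$ has integer masses, for large $n$ it has exactly one atom within $\delta$ of each $x_i^{\mathsf G}$ with $i\le K$, and no other atom in $[x_K^{\mathsf G}-2\delta,L/2]$. These atoms are $x_1,\dots,x_K$. Now test $\tilde\nu-\tilde\nu^{\mathsf G}$ against a function which equals $1$ within $\delta$ of $x_i^{\mathsf G}$ and vanishes beyond distance $2\delta$. We conclude that, for $i\le K$,
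\[
x_i-x_i^{\mathsf G}=o_P(1),\qquad n\tau^2\big(\ip{\hat v_i,v}^2-\ip{\hat v_i^{\mathsf G},v}^2\big)=o_P(1).
\]
We have $\tau\asymp n^{-1/3}$ if $w$ is finite, and $\tau\sim1-\la^2$ if $w=\infty$. Proposition \ref{p:gauss} now gives Theorem \ref{t:eig}(a) and the statements about $\hat v_i$ in Theorem \ref{t:ev}(a),(b).

\medskip\noindent\emph{Step 4: the right singular vectors.} Let $w$ be finite, and take $z=\hat\mu_i+\ri n^{-2/3}$. This point lies in $\bS_\ep$ with probability tending to one. There $M=\diag(1/\varrho,\varrho)+O(n^{2\ep-1/3})$, and $\la=1+O(n^{-1/3})$. For $e=(\varrho,-1)^\top$, formula \eqref{e:Mhat} gives
\[
D\,e^\top\hat Me=\varrho^2\cA-2\varrho(\cB+\la\det M)+\cC=O(n^{2\ep-1/3}).
\]
By \eqref{e:D} and the second formula in \eqref{e:Mhat},
\[
\ip{e,\pi_i}^2\le n^{-2/3}|\Im e^\top\hat Me|\le Cn^{4\ep-2/3}.
\]
Now $\sqrt{\hat\mu_i}=(1+o_P(1))\varrho\sqrt\phi$, and $|\ip{\hat v_i,v}|$ has exact order $n^{-1/6}$ in probability. Hence $\sqrt\phi\ip{\hat u_i,u}=(1+o_P(1))\ip{\hat v_i,v}$. \qed

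\subsection{Proof of Theorems \ref{t:eig} and \ref{t:ev} for $w=-\infty$}

Theorem \ref{t:eig}(a) with $\la=0$ shows that $n^{2/3}(\mu_1-\gamma)$ is tight. So Lemma \ref{l:point} applies whenever $\kappa\asymp\kappa_*=(\la-1/\la)^2$.

First take $E=E_*\pm\delta\kappa_*$ and $\psi=n^{-1/3}$. Replacing $\la$ by $\la_\pm$ moves $E_*$ by $o(\kappa_*)$. So \eqref{e:lln} carries over from $Z^{\mathsf G}$ to $Z$.

If $\la\le1+n^{-c}$, take $E=E_*+2x\varrho\kappa_*^{1/4}n^{-1/2}$ and $\psi=n^{-1/2}(E-\gamma)^{-1/4}$. Then $\psi\ge n^{-1/2+c/3}$ for large $n$. Replacing $\la$ by $\la_\pm$ moves $E_*$ by $o(\psi\sqrt{\kappa_*})=o(\kappa_*^{1/4}n^{-1/2})$. So \eqref{e:clt2} carries over as well. This proves Theorem \ref{t:eig}(b).

We turn to the singular vectors. With probability tending to one, $\hat\mu_2\le\mu_1<\hat\mu_1$, so $\hat\mu_1$ is simple. The function $\hat\mu_1(\la)=\|Y\|^2/\phi$ is convex in $\la$. Its derivative is $2\pi^{(1)}\pi^{(2)}$, where $\pi^{(1)},\pi^{(2)}$ are the entries of $\pi_1$. Apply \eqref{e:lln} at $\la$ and at $\la\pm\delta(\la-1)$, and let $\delta\downarrow0$. Convexity gives
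\[
\pi^{(1)}\pi^{(2)}=(1+o_P(1))\,\tfrac12\partial_\la E_*=(1+o_P(1))(\la-\la^{-3}).
\]

Comparing residues in \eqref{e:Mhat} gives $(\pi^{(1)}/\pi^{(2)})^2=\cA(\hat\mu_1)/\cC(\hat\mu_1)$. The functions $\cA$ and $\cC$ are monotone on $(\mu_1,\infty)$. By Lemma \ref{l:point} at $E_*\pm\delta\kappa_*$, we may therefore replace $\cA(\hat\mu_1)$ and $\cC(\hat\mu_1)$ by the entries of $M_0(E_*)$, up to $o_P(1)$. Since $t(E_*)=\la^{-2}$,
\[
\frac{\pi^{(1)}}{\pi^{(2)}}=\frac{1+o_P(1)}{\la(1+\la^{-2}/\phi)}.
\]
Multiply and divide the last two displays, and use $E_*=(\phi+\la^2)(1+\la^{-2}/\phi)$. This gives Theorem \ref{t:ev}(c). \qed

\subsection{Very Long Matrices}

By passing to subsequences, it remains to treat $m>m_0:=n^{200}$. In this range a Wishart matrix obeys a central limit theorem; see \cite{BG} for sharp results of this kind. A crude version is enough here.

Let $y_1,\dots,y_m$ be the columns of $Z$. Then
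\[
H-\phi I=m^{-1/2}\sum_{l=1}^m\sqrt n\,(y_ly_l^\top-I/n).
\]
The summands are i.i.d.\ and centered, their law does not involve $m$, and their entries have bounded third moments. Replace them one at a time by Gaussian matrices with the same covariance. By Taylor's formula, this changes $\E F(H-\phi I)$ by $O(\|F\|m^{-1/2})$. The resulting Gaussian law does not depend on $m$.

Let $Y_0$ be the model with $m_0$ columns, the same entry distribution, the same $\la$ and $v$, and any unit right signal vector. Write $H_0,\phi_0$ for its versions of $H,\phi$. Lemma \ref{l:couple}, with $d=n^2$, $r=n^{-11}$ and $\Delta=Cn^{-100}$, couples $H-\phi I$ and $H_0-\phi_0I$ to within $n^{-10}$ in operator norm, with probability tending to one. Since $\E\|Zu\|^2=1$,
\[
W:=YY^\top/\phi-\phi I=H-\phi I+\la^2vv^\top+O_P(\phi^{-1/2})
\]
in operator norm. The same holds for the corresponding matrix $W_0$. Hence $\|W-W_0\|=O_P(n^{-10})$.

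The theorems are already proved for $Y_0$. In particular, the relevant eigenvalues of $W_0$ are separated from the rest of its spectrum by at least $n^{-1}$, with probability tending to one. The corresponding eigenvalues of $W$ and $W_0$, and their eigenvectors up to sign, therefore differ by $O_P(n^{-9})$. Moreover $\hat\mu_i-\gamma$ is the $i$-th eigenvalue of $W$ minus $2+\phi^{-1}$, and both $\phi^{-1}$ and $\phi_0^{-1}$ are $O(n^{-99})$. The normalizing factors in \eqref{e:eig}, \eqref{e:lln}, \eqref{e:clt2} and Theorem \ref{t:ev} are $O(n)$. So every statement about $\hat s_i$ and $\hat v_i$ passes from $Y_0$ to $Y$.

Finally, $\hat s_i\ip{\hat u_i,u}=\ip{\hat v_i,Yu}=\la\sqrt\phi\ip{\hat v_i,v}+O_P(1)$, and $\hat s_i=\phi+O_P(1)$. Therefore
\[
\sqrt\phi\,\ip{\hat u_i,u}=\la\ip{\hat v_i,v}+O_P(\phi^{-1/2}).
\]
This gives the statements about $\hat u_i$, and completes the proofs of Theorems \ref{t:eig} and \ref{t:ev}. \qed

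\end{document}
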